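\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{definition}{Definition}
\newtheorem{prob}{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Terai's conjecture for sums of two squares]
{Number of solutions to $a^x+b^y=c^z$ and Terai's conjecture for sums of two squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Terai conjectured that if coprime integers $a,b,c>1$ satisfy $a^p+b^q=c^r$ with $p,q,r\ge 2$, then, apart from listed cases, $(p,q,r)$ is the only solution to $a^x+b^y=c^z$ in positive integers.
We prove this for $p=q=2$ and all $r\ge2$, with at most finitely many exceptions in total, all effectively computable. No congruence condition is imposed.
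The fundamental step applies to arbitrary exponents: a large solution in which $a^p$ and $b^q$ have nearly equal logarithms is the only solution.
We also prove uniqueness, with finitely many exceptions, in every family in which $a$ and $b$ are parametrized by reducible binary forms.
The main tool is an auxiliary polynomial in the three bases, combined with an arithmetic multiplicity estimate.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the uniqueness of solutions to a unit equation whose terms are powers of three given integers.
Its starting point is the work of Miyazaki and Pink \cite{MiPi2}, in which one base is fixed or the bases are tied by a congruence.
Here all three bases vary, and it is one of the solutions that is prescribed.

We begin with some history. The equation is
\begin{equation}\label{abc}
a^x+b^y=c^z,
\end{equation}
where $a,b,c$ are pairwise coprime integers greater than 1 and the unknowns $x,y,z$ are positive integers.
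Mahler showed that it has finitely many solutions, and Gel'fond made this effective (see the survey \cite{LSS}).
Extending a theorem of Bennett \cite{Be} on Pillai's equation, Miyazaki and Pink \cite{MiPi1} proved that there are at most two solutions unless $\{a,b\}=\{3,5\}$ and $c=2$.
Scott and Styer \cite{ScSt} conjectured that there is at most one, apart from the family
\[
2+(2^n-1)=2^n+1,\qquad 2^{n+2}+(2^n-1)^2=(2^n+1)^2
\]
and a short list of sporadic triples.
This is known for a few individual values of $c$, among them $2$, $3$, $5$, $6$, $7$, $13$, $17$, $97$, $257$ and $65537$ \cite{Sc,MiPi2,MiPi3,MSS}.

The most studied part of their conjecture is older and goes back to Terai \cite{Te}.

\begin{conj}\label{terai}
If equation \eqref{abc} has a solution $(p,q,r)$ with $p,q,r\ge2$, then it has no other solution, unless $\{a,b\}=\{2,7\}$ and $c=3$, or $\{a,b\}=\{2,2^n-1\}$ and $c=2^n+1$.
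\end{conj}

For fixed exponents with $1/p+1/q+1/r<1$ only finitely many triples $(a,b,c)$ are concerned \cite{DaGr}.
When the sum exceeds 1, the triples form finitely many families parametrized by binary forms \cite{Beu}.
Most of the literature treats $p=q=2$, where the case $r=2$ is the conjecture of Je\'smanowicz \cite{Je} on primitive Pythagorean triples.
For general $r$, the closest earlier results are those of Cipu and Mignotte \cite{CiMi} and of Luca \cite{Lu}, the latter made explicit by Miyazaki \cite{Mi}.

\begin{prop}
Among the quadruples $(a,b,c,r)$ with $a^2+b^2=c^r$ and $r\ge2$, Conjecture \ref{terai} has at most finitely many exceptions in each of the following cases.
\begin{itemize}
\item[\rm(i)] $r$ is odd, $a\equiv2\pmod4$ and $b\equiv3\pmod4$.
\item[\rm(ii)] $a$ and $b$ are the absolute values of the real and imaginary parts of $(m+\sqrt{-1})^r$ for an even integer $m$.
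\end{itemize}
\end{prop}

The congruences in (i) force $x=2$ in a second solution, and the proof ends with Siegel's ineffective theorem.
Case (ii) requires $c=m^2+1$. Our main result removes all such conditions.

\begin{thm}\label{th1}
There is an effectively computable absolute constant $\mathcal C_1$ with the following property.
If $a^2+b^2=c^r>\mathcal C_1$ with $r\ge2$, then $(2,2,r)$ is the only solution to equation \eqref{abc}.
\end{thm}

Thus Conjecture \ref{terai} for sums of two squares is reduced, for all $r$ at once, to a finite computation.

Theorem \ref{th1} rests on two further results. The first applies to all exponents, including 1, so it also bears on the conjecture of Scott and Styer.

\begin{thm}\label{th2}
For any positive integers $p$ and $q$ there are effectively computable positive constants $\mathcal C_2$ and $\mathcal C_3$ with the following property.
Suppose that $a^p+b^q=c^r$ with $r\ge1$, and put $H=r\log c$. If
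\[
H>\mathcal C_2\quad\text{and}\quad \min\{a^p,b^q\}>\exp\Bigl(H-\frac{\mathcal C_3H}{\log^2H}\Bigr),
\]
then $(p,q,r)$ is the only solution to equation \eqref{abc}.
\end{thm}

The second needs a definition.

\begin{definition}
Let $f_1,f_2,f_3\in\Q[u,v]$ be non-constant, squarefree and pairwise coprime forms with $f_1^p+f_2^q=f_3^r$.
We call $(f_1,f_2,f_3)$ split if both $f_1$ and $f_2$ are reducible over $\Q$.
We say that it represents $(a,b,c)$ if $a,b,c$ are its values at a pair $(u_0,v_0)$ of coprime integers.
\end{definition}

\begin{thm}\label{th3}
Among the triples $(a,b,c)$ represented by a given split triple of forms, only finitely many allow equation \eqref{abc} a solution other than $(p,q,r)$. They are effectively computable.
\end{thm}

The forms $(u^q-v^q)/2$, $uv$, $(u^q+v^q)/2$ give another classical case of Conjecture \ref{terai}.

\begin{cor}
For fixed $q\ge2$, Conjecture \ref{terai} holds for all but finitely many triples with $a^2+b^q=c^2$ and $b$ odd.
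\end{cor}

As in \cite{MiPi2}, two solutions yield a divisibility relation, here $b\mid c^k-1$, which is combined with Bugeaud's $m$-adic estimate.
Beyond this point we use Runge's method.
An auxiliary polynomial in three variables is shown to vanish at $(a,b,c)$ to high order along a one-parameter subgroup, and at many translates of this point by roots of unity.
The resulting bound for $\log c$ is strong enough to contradict Baker's theory.
The multiplicity estimate follows Philippon \cite{Ph} and Faltings \cite{Fa}, and a degenerate case is treated by differentiating a three-term identity, as in \cite{BrMa}.
Lemma \ref{two} is a version of the Thue--Siegel principle of Bombieri \cite{Bo}.

The paper is organized as follows.
Section \ref{sec-pre} collects the basic relations between two solutions.
Section \ref{sec-bound} contains the main estimate, from which Theorem \ref{th2} is deduced in Section \ref{sec-th2}.
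Sections \ref{sec-pre3} and \ref{sec-th3} prove Theorem \ref{th3}, keeping track of the dependence on the forms, and Section \ref{sec-th1} proves Theorem \ref{th1}.
The last section describes what remains open.

\section{Preliminaries for Theorem \ref{th2}}\label{sec-pre}

We fix $p$ and $q$. Unless stated otherwise, the constants in $\ll$ and $O(\cdot)$, and those implicit in the words ``large'' and ``small'', are effectively computable and depend only on $p$ and $q$. In particular, they do not depend on $r$.
We write ${\rm h}$ for the absolute logarithmic height, and $\|G\|$ for the sum of the absolute values of the coefficients of a polynomial $G$.

We quote three standard results.

\begin{prop}[Siegel's lemma, {\cite[\S2.9]{BoGu}}]\label{siegel}
A Galois-stable set of $m$ linear forms in $n>m$ variables, with algebraic coefficients and heights at most $\eta$, has a nonzero common zero in $\Z^n$ of height at most $\frac{m}{n-m}(\eta+\log n)$.
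\end{prop}

\begin{prop}[\cite{BaWu}]\label{baker}
If $\alpha_1,\alpha_2\in\Q(\sqrt{-1})^\times$ and $b_1,b_2\in\Z$ satisfy $\alpha_1^{b_1}\alpha_2^{b_2}\ne1$, then
\[
-\log|\alpha_1^{b_1}\alpha_2^{b_2}-1|\le C_0\,(1+{\rm h}(\alpha_1))(1+{\rm h}(\alpha_2))\log(2+|b_1|+|b_2|)
\]
with an effectively computable absolute constant $C_0$.
\end{prop}

\begin{prop}[{\cite[Theorem 2]{Bu}}]\label{bugeaud}
Let $M>1$ with $M\not\equiv2\pmod4$. Let $\alpha_1,\alpha_2$ be multiplicatively independent rationals congruent to $1$ modulo $M$, and let $H_i\ge\max\{{\rm h}(\alpha_i),\log M\}$.
If $n\ge1$ and $M^e$ divides $\alpha_1-\alpha_2^n$, then
\[
e\le\frac{53.6H_1H_2}{\log^4M}\max\Bigl\{\log\Bigl(\frac1{H_2}+\frac n{H_1}\Bigr)+\log\log M+0.64,\ 4\log M\Bigr\}^2.
\]
\end{prop}

Until the end of Section \ref{sec-th2}, suppose that
\begin{equation}\label{sys}
a^p+b^q=c^r,\qquad a^X+b^Y=c^Z,\qquad (X,Y,Z)\ne(p,q,r).
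\end{equation}
Exchanging the roles of $a$ and $b$ if necessary, we assume that $a^X>b^Y$. Put
\[
H=r\log c,\qquad L=\log H,
\]
and assume that $H$ is large and $\min\{a,b\}>2^{p+q}$.
Hu and Le \cite{HuLe} proved that $\max\{X,Y,Z\}<6500\log^3\max\{a,b,c\}$. Hence each of $r,X,Y,Z$ is at most $e^{O(L)}$.

Put
\[
k=rX-pZ,\quad \kappa=k/r,\quad \Delta=qZ-rY,\quad s_0=\frac{a^p}{c^r},\quad \tau_0=\frac{a^X}{c^Z},
\]
and define $\delta\in(0,1)$ by $s_0=e^{-\delta H}$. Then
\begin{equation}\label{ident}
1-s_0=b^q/c^r,\qquad 1-\tau_0=b^Y/c^Z,\qquad \tau_0^p=c^ks_0^X.
\end{equation}

\begin{lem}\label{basic}
The following hold.
\begin{itemize}
\item[\rm(i)] $k\ge1$, $\Delta\ne0$, $b\mid c^k-1$ and $\kappa<\delta X$.
\item[\rm(ii)] $\log b=H/q+O(L)$ and $\kappa\ge1/(2q)$.
\item[\rm(iii)] $Y\ll\kappa$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Suppose that $k=0$. Then $b^q=W^i-U^i$ and $b^Y=W^j-U^j$, where $U$ is a power of $a$, $W$ is a power of $c$, and $i\ne j$.
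Zsigmondy's theorem gives $\{i,j\}=\{1,2\}$. So $b$ divides both $W-U$ and $W+U$, whence $b=2$, a contradiction.
The same argument shows that $\Delta\ne0$.

Modulo $b$ we have $c^{rX}\equiv a^{pX}\equiv c^{pZ}$. Hence $b\mid c^{|k|}-1$, and $|k|\log c>p\log2$.
Since $1/2<\tau_0<1$, the last identity in \eqref{ident} gives
\[
0<\delta XH-k\log c<p\log2 .
\]
As $\delta>0$, it follows that $k>0$ and $\kappa<\delta X$.

(ii) We have $\delta H>(k\log c)/X>1/X$. Thus $b^q/c^r=1-e^{-\delta H}\gg1/X$, which gives the first assertion.
The second follows from $c^k>b$.

(iii) Apply Proposition \ref{bugeaud} with $\alpha_1=c^k$, $\alpha_2=1/s_0$, $n=X$, $H_1=\kappa H$ and $H_2=H$.
Take $M=b/2$ if $b\equiv2\pmod4$, and $M=b$ otherwise.
By \eqref{ident}, $\alpha_1-\alpha_2^X=c^k(1-\tau_0^{-p})$ is divisible by $M^Y$. Since $\log M\gg H$, we obtain $Y\ll\kappa$.
\end{proof}

In particular, if $\delta$ is small, then
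\begin{equation}\label{small}
Y\ll\kappa<\delta X,\qquad Z\ge rX/(2p),\qquad \Delta\ge k.
\end{equation}

\section{Upper bounds for bases}\label{sec-bound}

The aim of this section is the bound $H\ll kL$ for small $\delta$. We first treat a degenerate case.

\begin{lem}\label{branch}
Let $j$ be a positive integer and $n$ a positive common divisor of $k$ and $j\Delta$. Assume that $\log\gcd(b,c^n-1)\ge H/j$.
If $\delta$ is small and $H$ is large, then $H\ll\kappa L$. Here all constants may also depend on $j$.
\end{lem}

\begin{proof}
{\bf Step 1.} {\it A family of power series.}
For each $\rho$ with $\rho^{qj}=1$, consider the equation
\begin{equation}\label{fix}
w=(1-z^q)^{-Xn/k}\bigl(1-\rho z^Yw^{-\Delta/(qn)}\bigr)^{pn/k},
\end{equation}
where the powers are binomial series. Put $Q=(2pqk)^2$.
If $pqk\lambda\in\Z$, then $(1+Qy)^\lambda\in1+4y\Z[[y]]$.
Hence the substitution $z=Q^2t$, $w=1+Qy$ turns \eqref{fix} into an equation
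\[
y=t\,\Theta_\rho(t,y),\qquad \Theta_\rho\in\Z[\rho][[t,y]].
\]
It has a unique solution $y\in t\Z[\rho][[t]]$. Let $w_\rho$ be the corresponding series $w$.
For any prime $\ell$ and any $t\in\overline{\Q}_\ell$ of positive valuation, the equation is a contraction in $y$, so this series gives its only solution of positive valuation.

With $w=e^{n\psi}$, equation \eqref{fix} reads
\[
k\psi=-X\log(1-z^q)+p\log(1-\rho z^Ye^{-\Delta\psi/q}).
\]
When $|z|$ is at most a small constant times $(X+\Delta)^{-2}$, this defines a contraction of the complex disc $|\psi|\le1/\Delta$.
So $w_\rho$ is holomorphic for such $z$, and $|w_\rho|\le e$ because $n\le k\le\Delta$.
By Cauchy's inequality, the coefficient of $t^m$ in $(1-z^q)^iw_\rho^l$ is at most $e^{O(i+l+mL)}$ in absolute value.

\smallskip\noindent{\bf Step 2.} {\it The series take the value $c^n$.}
Put $b_0=\gcd(b,c^n-1)$ and $b_1=b_0/\gcd(b_0,Q^2)$, so that $\log b_1\ge H/j-O(L)$.
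Let $\ell$ be a prime factor of $b_1$. Choose $\gamma\in\overline{\Q}_\ell$ with $\gamma^q=c$, and put
\[
z_0=b\gamma^{-r},\qquad t_0=z_0/Q^2,\qquad w_0=c^n.
\]
Then $\nu_\ell(t_0)\ge\nu_\ell(b_1)>0$, and $s_0,\tau_0,w_0$ lie in $1+Q\ell\Z_\ell$.
The group $1+4\ell\Z_\ell$ is torsion-free, so \eqref{ident} gives
\[
w_0=s_0^{-Xn/k}\tau_0^{pn/k},\qquad s_0=1-z_0^q,\qquad \tau_0=1-z_0^Y\gamma^{-\Delta}.
\]
Moreover $\gamma^{-\Delta}=\rho w_0^{-\Delta/(qn)}$ with $\rho^{qj}=1$, since $n\mid j\Delta$.
Thus $(z_0,w_0)$ satisfies \eqref{fix}. By Step 1, $c^n=w_\rho(z_0)$ for some $\rho$ depending on $\ell$.

\smallskip\noindent{\bf Step 3.} {\it An auxiliary polynomial.}
Let $K$ be a large constant and $T=\lfloor K^2\kappa/(2qj)\rfloor$.
We seek a nonzero $G\in\Z[s,w]$ with $\deg_sG\le K\kappa$ and $\deg_wG\le K$ such that all the series
\[
G(1-z^q,w_\rho)=\sum_m g_{\rho,m}t^m
\]
vanish to order at least $T$.
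There are more than $K^2\kappa$ unknowns and at most half as many conditions.
By Proposition \ref{siegel} and Step 1, such a $G$ exists with $\log\|G\|\ll\kappa L$.

By Step 2, the integer $c^{r\lfloor K\kappa\rfloor}G(s_0,c^n)$ is divisible by $b_1^T$.
Its absolute value is at most $\exp(2K\kappa H+O(\kappa L))$.
If $K$ is large, then $T/j\ge4K\kappa$, and therefore $G(s_0,c^n)=0$.

In Step 4 we show that each series has finite order $m_\rho\ll\kappa$.
Granting this, the product $g=\prod_\rho g_{\rho,m_\rho}$ is a nonzero rational integer, because the Galois group permutes the series. Also $\log|g|\ll\kappa L$.
For each $\ell\mid b_1$ we have $\sum_m g_{\rho,m}t_0^m=0$ for some $\rho$, so $\nu_\ell(g)\ge\nu_\ell(t_0)\ge\nu_\ell(b_1)$.
Hence $b_1\mid g$, and the lemma follows.

\smallskip\noindent{\bf Step 4.} {\it The order of vanishing.}
Factor $G(1-z^q,w)$ as a polynomial in $w$ over the field of Puiseux series in $z$. Its leading coefficient has order $O(\kappa)$.
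So it suffices to show that $m=\ord(w_\rho-\omega)\ll\kappa$ for each root $\omega$, where a priori $m$ may be infinite. We may assume that $m>Y$.

The field $\mathcal K=\mathbb C(z,\omega)$ has degree at most $K$ over $\mathbb C(z)$.
As a function on the corresponding curve, $\omega$ has degree $O(\kappa)$. By implicit differentiation, so do $\omega'$ and $\omega''$. Put
\[
U=(1-z^q)^{X/p}\omega^{k/(pn)},\qquad V=\rho z^Y\omega^{-\Delta/(qn)}.
\]
By \eqref{fix}, $U+V=1+O(z^m)$.
The logarithmic derivatives $\lambda_1=U'/U$ and $\lambda_2=V'/V$ lie in $\mathcal K$ and have degree $O(\kappa)$. Further $\ord\lambda_1>-1=\ord\lambda_2$.
Differentiation gives $\lambda_1U+\lambda_2V=O(z^{m-1})$, and hence
\[
V=S+O(z^m),\qquad\text{where } S=\lambda_1/(\lambda_1-\lambda_2).
\]
Since $\ord V=Y<m$, it follows that $S'/S-\lambda_2=O(z^{m-Y-1})$.
The left-hand side is an element of $\mathcal K$ of degree $O(\kappa)$. If it is nonzero, then $m\ll\kappa+Y\ll\kappa$, as required.

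If it is zero, then $V=S$. Also $(1-S)'=-\lambda_2S=\lambda_1(1-S)$, so $U=1-S$.
Thus $U$ and $V$ are elements of $\mathcal K$ of degree $O(\kappa)$. Comparing degrees in
\[
U^{p\Delta}V^{qk}=\rho^{qk}z^{qkY}(1-z^q)^{X\Delta}
\]
gives $X\Delta\ll(\Delta+k)\kappa$. This contradicts \eqref{small} when $\delta$ is small.
\end{proof}

For the general case we need heights of varieties.
Let $A,B,C$ be coordinates on $\mathbb A^3$.
For an irreducible subvariety $V$, let $\deg V$ and $\hat h(V)$ be the degree and the canonical height of its closure in $(\mathbb P^1)^3$ with respect to $\mathcal O(1,1,r)$.
Over $\overline\Q$ the height is normalized by averaging over conjugates. Both functions are extended additively to cycles.
The following facts come from the theory of canonical mixed heights in \cite{DKS}; see in particular Theorem 2.58 and Proposition 2.64 there.

\begin{prop}\label{heights}
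The following hold.
\begin{itemize}
\item[\rm(i)] The degree and the height are non-negative, and are unchanged when the coordinates are multiplied by roots of unity.
We have $\deg\mathbb A^3=6r$ and $\hat h(\mathbb A^3)=0$. A point $(x_1,x_2,x_3)$ has height ${\rm h}(x_1)+{\rm h}(x_2)+r\,{\rm h}(x_3)$.
\item[\rm(ii)] Let $\mathcal Z$ be an effective equidimensional cycle over $\Q$. Let $G\in\Z[A,B,C]$ have partial degrees at most $D,D,rD$ and vanish on no component of $\mathcal Z$. Then
\[
\deg(\mathcal Z\cdot G)\le D\deg\mathcal Z,\qquad \hat h(\mathcal Z\cdot G)\le D\hat h(\mathcal Z)+\deg\mathcal Z\,\log\|G\|.
\]
\item[\rm(iii)] Let $\mathcal Z$ be a reduced curve over $\Q$ whose projection to the $(A,C)$-plane is finite, and let $G\in\Z[A,C]$ be the primitive squarefree equation of the image.
Then $r\deg_AG+\deg_CG\le\deg\mathcal Z$, and the logarithmic Mahler measure of $G$ is at most $\hat h(\mathcal Z)$.
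\end{itemize}
\end{prop}

\begin{lem}\label{main}
If $\delta$ is small, then $H\ll kL$.
\end{lem}

\begin{proof}
Put $P=(a,b,c)$, and note that $\hat h(P)\ge H$. Let $K$ be a large constant, and put
\[
D=\lceil K\kappa\rceil,\qquad I=2pqD,\qquad T=3qI+8qD.
\]
Then $rD\ll k$. By \eqref{small} we have $Y\le D$ and, once $\delta$ is small, $D<X$ and $rD<Z$.

\smallskip\noindent{\bf Step 1.} {\it An auxiliary polynomial.}
There are at least $rD^3/Y$ monomials $A^\alpha B^{Yl}C^\gamma$ with $\alpha\le D$, $Yl\le D$ and $\gamma\le rD$.
Sort them by the class of $(\alpha,\gamma+Zl)$ modulo the lattice spanned by $(p,-r)$ and $(X,-Z)$, which has index $k$.
Some class $\mathcal M$ contains at least $KD^2/Y$ of them.
Let $(\alpha_0,\gamma_0)$ be the pair attached to one member of $\mathcal M$. For each member write
\[
(\alpha,\gamma+Zl)=(\alpha_0,\gamma_0)+i(p,-r)+i'(X,-Z).
\]
Then $|i|,|i'|\le e^{O(L)}$, and the value of the monomial at $P$ is
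\[
a^{\alpha_0}c^{\gamma_0}\,s_0^i\,\tau_0^{i'}(1-\tau_0)^l.
\]
Distinct members have distinct $i$. Indeed, given $i$, the bound $D<X$ determines $\alpha$ and $i'$, and then $rD<Z$ determines $l$ and $\gamma$.

To an integral combination $F$ of the members of $\mathcal M$, attach the same combination $\Phi(s,\tau)$ of the functions $s^i\tau^{i'}(1-\tau)^l$.
We require the coefficient of $(1-s)^\mu(1-\tau)^\nu$ in the expansion of $\Phi$ at $(1,1)$ to vanish whenever $q\mu+Y\nu<T$.
These are at most $2T^2/Y$ linear conditions, with integer coefficients of size $e^{O(DL)}$.
For large $K$, Proposition \ref{siegel} gives a solution $F\ne0$ with $\log\|F\|\ll DL$.

\smallskip\noindent{\bf Step 2.} {\it Vanishing at $P$.}
The derivation
\[
\partial=YZ\,A\partial_A+XZ\,B\partial_B+XY\,C\partial_C
\]
multiplies a member of $\mathcal M$ by $Y(Z\alpha_0+X\gamma_0-ki)$.
It therefore corresponds to the operator $Y(Z\alpha_0+X\gamma_0-k\,s\partial_s)$ on $\Phi$, which lowers the weight $q\mu+Y\nu$ by at most $q$.
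By \eqref{ident}, the integer $\partial^mF(P)$ is divisible by $b^{T-qm}$.

Let $m\le3I$. Then $\log\|\partial^mF\|\ll DL$, so $|\partial^mF(P)|\le e^{3DH+O(DL)}$.
On the other hand, $b^{T-qm}\ge b^{8qD}=e^{8DH+O(DL)}$. Hence
\[
\partial^mF(P)=0\qquad(0\le m\le3I).
\]

\smallskip\noindent{\bf Step 3.} {\it The multiplicity estimate.}
For $0\le e\le3$, let $\mathcal J_e$ be the ideal generated by the $\partial^mF$ with $m\le eI$.
The dimensions at $P$ of their zero sets are non-increasing and lie in $\{0,1,2\}$.
So for some $e\le2$, the zero sets of $\mathcal J_e$ and $\mathcal J_{e+1}$ have a common irreducible component $V$ over $\overline\Q$ through $P$.
Let $d$ be its dimension and $\mathfrak p$ its ideal.

The ideal $\mathfrak p$ is not stable under $\partial$. Otherwise $\partial^mF(P)=0$ for all $m$, which is impossible because the terms of $F$ have distinct eigenvalues and do not vanish at $P$.
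Choose $G_0\in\mathfrak p$ with $\partial G_0\notin\mathfrak p$. In the local ring at $\mathfrak p$, consider the ideals
\[
\mathfrak q_i=\{G:\ \partial^mG\in\mathfrak p\text{ for all }m\le i\}.
\]
We have $G_0^i\in\mathfrak q_{i-1}\setminus\mathfrak q_i$ and $\mathcal J_e\subset\mathfrak q_I$. Thus $\mathcal J_e$ has length greater than $I$ along $V$.

The group
\[
\Gamma=\{(\zeta_1,\zeta_2,\zeta_3):\ \zeta_1^p=\zeta_3^r,\ \ \zeta_1^X=\zeta_2^Y=\zeta_3^Z\}\subset(\overline\Q^\times)^3
\]
has order $kY$. Each of its elements multiplies all members of $\mathcal M$ by the same root of unity, and so preserves $\mathcal J_e$.
Let $\mathcal W$ be the union of the images of $V$ under $\Gamma$ and the Galois group.
Every component of $\mathcal W$ contains a point of $\Gamma P$, and is a component of the zero set of $\mathcal J_e$ of length greater than $I$.

Starting from $\mathbb A^3$, intersect $3-d$ times with an integral combination of the generators of $\mathcal J_e$. After each intersection, discard the components which contain no component of $\mathcal W$.
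At each stage there are at most $6rD^2$ components, and none lies in the zero set of $\mathcal J_e$.
So the combination can be chosen to vanish on none of them, with coefficients at most $6rD^2$.
The final cycle contains each component of $\mathcal W$ with multiplicity greater than $I$, since this multiplicity is the length of a complete intersection ideal contained in $\mathcal J_e$.
Proposition \ref{heights} now gives
\begin{equation}\label{W}
\deg\mathcal W\ll rD^{2-d},\qquad \hat h(\mathcal W)\ll rD^{2-d}L.
\end{equation}

If $d=0$, then $kH\le\hat h(\mathcal W)\ll rD^2L\ll k^2L$, and we are done.

If $d=2$, then the $(I+1)$-th power of the equation of $\mathcal W$ divides $F$. As $I\ge D$, this equation involves only $C$.
It vanishes at the numbers $\zeta_3c$, of which there are at least $k/p$.
Hence $(I+1)k/p\le rD$, contrary to Lemma \ref{basic}\,(ii).

So let $d=1$. Then $\deg\mathcal W\ll k$ and $\hat h(\mathcal W)\ll kL$.
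Let $\Pi$ be the surface $A^p+B^q=C^r$.
If $V\not\subset\Pi$, we intersect the union of the conjugates of $V$ with $\Pi$. The result contains $P$, and Proposition \ref{heights}\,(ii) gives $H\ll kL$.

\smallskip\noindent{\bf Step 4.} {\it The case of a curve $V\subset\Pi$.}
Let $\mathcal W_0$ be the union of the components of $\mathcal W$ lying in $\Pi$.
It is defined over $\Q$ and stable under the subgroup $\Gamma_0\subset\Gamma$ given by $\zeta_2^q=\zeta_3^r$.
The third coordinates of the elements of $\Gamma_0$ form a cyclic group, say of order $n$.
The defining relations give $n\mid k$, $n\mid\Delta$ and $|\Gamma_0|\le pqn$.

If $\zeta\in\Gamma\setminus\Gamma_0$, then $\Pi\cap\zeta\Pi$ lies in the plane $B=0$, which contains no component of $\mathcal W$.
Hence the translates of $\mathcal W_0$ by distinct cosets of $\Gamma_0$ have no common component.
There are at least $k/(pqn)$ cosets, so
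\[
\deg\mathcal W_0\ll n,\qquad \hat h(\mathcal W_0)\ll nL.
\]

Let $G(A,C)$ be the equation of the projection of $\mathcal W_0$, and let $g\in\Z[C]$ be the resultant of $A^p-C^r$ and $G$ with respect to $A$.
It is nonzero, because $B$ vanishes on no component of $\mathcal W_0$.
By Proposition \ref{heights}\,(iii), $\deg g\ll n$ and $\log\|g\|\ll nL$.
The invariance under $\Gamma_0$ shows that $g$ is a power of $C$ times $g_1(C^n)$, where $g_1\in\Z[w]$ has bounded degree.
Since $G(a,c)=0$ and $a^p\equiv c^r\pmod b$, we have $b\mid g_1(c^n)$.

Write $g_1=g_2g_3$, where $g_2$ is the product of the cyclotomic factors.
Then $g_2$ divides $(w^{j_0}-1)^{j_0}$ for a constant $j_0$.
The resultant of $g_3$ and $w^{k/n}-1$ is nonzero and has absolute value at most $\|g_3\|^{k/n}\le e^{O(kL)}$.
It is divisible by $\gcd(b,g_3(c^n))$, because $b\mid c^k-1$. Therefore
\[
\log b\le O(kL)+j_0\log\gcd(b,c^{j_0n}-1).
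\]
So either $H\ll kL$, or $\log\gcd(b,c^{n'}-1)\ge H/(2qj_0)$ with $n'=\gcd(k,j_0n)$.
In the latter case Lemma \ref{branch} applies to $n'$ with $j=2qj_0$, and gives $H\ll\kappa L\le kL$.
\end{proof}

\section{Proof of Theorem \ref{th2}}\label{sec-th2}

\begin{lem}\label{delta}
We have $\delta\gg L^{-2}$. Moreover, there is a constant $\delta_0>0$ such that $Z\gg H/L$ whenever $\delta\le\delta_0$.
\end{lem}

\begin{proof}
We may assume that $\delta\le\delta_0$, where $\delta_0$ is small.
By \eqref{small} and Lemma \ref{main}, $Z\gg rX>k\gg H/L$.
Also, \eqref{small} gives $b^Y\le c^{Z/2}$.
Proposition \ref{baker}, applied to $a^Xc^{-Z}-1=-b^Y/c^Z$, then yields
\[
XH\ll Z\log c\ll HL\log c.
\]
Thus $rX\ll HL$, and $H\ll kL<\delta rXL\ll\delta HL^2$.
\end{proof}

Under the hypotheses of Theorem \ref{th2}, both $a$ and $b$ are large.
If there were a second solution, then, after labelling as in Section \ref{sec-pre}, we would have $\delta<\mathcal C_3L^{-2}$.
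For small $\mathcal C_3$ this contradicts Lemma \ref{delta}. The theorem is proved.

\section{Preliminaries for Theorem \ref{th3}}\label{sec-pre3}

Two more lemmas are needed. The first will bound the exponents of a second solution. The second bounds the bases once the exponents are fixed.

\begin{prop}[Roth's lemma, {\cite[Lemma 6.3.7]{BoGu}}]\label{roth}
Let $F\in\Z[x_1,x_2]$ be nonzero with partial degrees at most $d_1,d_2$. Let $\xi_1,\xi_2\in\Q$ and $0<\sigma\le1/2$. Assume that $d_2\le\sigma d_1$ and
\[
d_j\,{\rm h}(\xi_j)\ge\sigma^{-1}(\log\|F\|+8d_1)\qquad(j=1,2).
\]
Then $\partial_1^{i}\partial_2^{l}F(\xi_1,\xi_2)\ne0$ for some $i,l$ with $i/d_1+l/d_2\le4\sqrt\sigma$.
\end{prop}

\begin{lem}\label{two}
Let $g_1,\dots,g_4\in\Z[u,v]$ be primitive squarefree forms of degrees $r_j\ge1$, with $r_j\le R$ and $\log\|g_j\|\le R$.
Let $u_0,v_0$ be coprime integers at which no $g_j$ vanishes, with $h=\log\max\{|u_0|,|v_0|\}\ge1$.
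Let $U_0,V_0$ be coprime positive integers, and put $W_0=U_0+V_0$ and $N=\log W_0$.
For $j=1,2,3$, let $n_j>1$ divide $g_j(u_0,v_0)$, and suppose that
\[
n_1^{m_1}\mid U_0,\qquad n_2^{m_2}\mid V_0,\qquad n_3^{m_3}\mid W_0
\]
with positive integers $m_j$. Put $\alpha_j=\log n_j$ and $\beta_j=m_j\alpha_j$ for $j\le3$, and
\[
\alpha_4=r_4h-\log|g_4(u_0,v_0)|,\qquad \beta_4=\log(W_0/V_0).
\]
If $\alpha_4>0$ and
\[
\Sigma:=\sum_{j=1}^4\frac{\alpha_j\beta_j}{r_j}\ge(2+\eta)hN
\]
with $0<\eta\le1$, then $\min\{h,N/h\}\ll(R/\eta)^3$.
\end{lem}

\begin{proof}
Suppose that $h$ and $N/h$ both exceed a large multiple of $(R/\eta)^3$.
Let $D$ be sufficiently large in terms of all the data, and put
\[
d_1=\lfloor D/h\rfloor,\qquad d_2=\lfloor D/N\rfloor,\qquad T_j=\Bigl(2+\frac\eta4\Bigr)\frac{\alpha_j\beta_j}{r_j\Sigma}D.
\]
Put $\ell_1=U$, $\ell_2=\ell_4=W-U$ and $\ell_3=W$.
Let $\mathcal I_j(T)$ be the ideal of $\Q[u,v,U,W]$ generated by the $g_j^i\ell_j^l$ with $i\alpha_j+l\beta_j\ge T$.

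Let $F(u,v;U,W)$ be bihomogeneous of bidegree $(d_1,d_2)$. Expand it in powers of $\ell_j$ and $W$, or of $\ell_3$ and $U$ if $j=3$.
Then $F\in\mathcal I_j(T)$ means that the coefficient of $\ell_j^l$ is divisible by $g_j^i$, where $i\ge0$ is least with $i\alpha_j+l\beta_j\ge T$.
For $T=T_j$ this amounts to $r_jT_j^2/(2\alpha_j\beta_j)+o(D^2)$ vanishing conditions at the roots of $g_j$, each of height $O(Rd_1)$.
Their total number is
\[
\frac{(2+\eta/4)^2D^2}{2\Sigma}+o(D^2)\le\Bigl(1-\frac\eta8\Bigr)\frac{D^2}{hN},
\]
while there are more than $D^2/(hN)$ unknowns.
Proposition \ref{siegel} gives a nonzero integral $F$ lying in all four ideals $\mathcal I_j(T_j)$, with $\log\|F\|\ll Rd_1/\eta$.

Apply Proposition \ref{roth} at $(u_0/v_0,U_0/W_0)$, with $\sigma$ a small multiple of $(\eta/R)^2$.
We obtain $F^*=\partial_u^i\partial_U^lF/(i!\,l!)$ whose value $F_0$ at $(u_0,v_0;U_0,W_0)$ is a nonzero integer.
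Since $\alpha_j\le2Rh$ and $\beta_j\le N$, we have $i\alpha_j+l\beta_j\le8R\sqrt\sigma D\le\eta D/40$.
Hence $F^*\in\mathcal I_j(T_j')$ with $T_j'=T_j-\eta D/40$.

For $j\le3$, Gauss's lemma shows that $F_0$ is divisible by a power of $n_j$ which is at least $e^{T_j'}$. The $n_j$ are pairwise coprime.
For $j=4$, dividing a form of degree at most $d_1$ by a power of $g_4$ multiplies its norm by at most $2^{d_1}$. So
\[
\log|F_0|\le2D-T_4'+O(Rd_1/\eta).
\]
Together these give $(2+\eta/4-\eta/10)D\le2D+O(RD/(\eta h))$, which is a contradiction.
\end{proof}

The next result is Skolem's form of Runge's theorem, made effective by Walsh \cite{Wa}.

\begin{prop}\label{skolem}
Let $E\in\Z[u,v]$ be irreducible over $\Q$ with $E(0,0)=0$. Then the solutions of $E(u,v)=0$ in coprime integers are effectively bounded.
\end{prop}

\begin{lem}\label{fixed}
Fix a split triple of forms, and fix exponents with $X/p>Z/r>Y/q$.
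Then the triples $(a,b,c)$ which are represented by the forms and satisfy \eqref{sys} are effectively bounded.
\end{lem}

\begin{proof}
The polynomial $f_1^X+f_2^Y-f_3^Z$ is nonzero, since its three parts have distinct degrees.
Let $E$ be an irreducible factor vanishing at $(u_0,v_0)$.
By Proposition \ref{skolem}, it suffices to derive a contradiction from $E(0,0)\ne0$.

Consider $f_1,f_2,f_3$ as functions on a complex component of $E=0$ through $(u_0,v_0)$.
They are nonzero and have no common zero. Put $s=f_1^p/f_3^r$ and $\tau=f_1^X/f_3^Z$.
At any place, let $e_1,e_2,e_3$ be the orders of $f_1^p,f_2^q,f_3^r$.
Each of the triples
\[
(e_1,e_2,e_3),\qquad (e_1X/p,\ e_2Y/q,\ e_3Z/r)
\]
attains its minimum at least twice.
If the minimum is $0$, then at most one $e_j$ is positive.
If it is negative, the order of the ratios forces $e_1>e_2=e_3$, and then $(s,\tau)=(0,1)$ at that place. Such places exist, so $s$ and $\tau$ are non-constant.

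Let $\Phi(s,\tau)=0$ be the irreducible relation between them.
We have shown that the only points of this curve with a coordinate in $\{0,1,\infty\}$ are $(0,1)$, $(0,0)$, $(1,1)$ and $(\infty,\infty)$.
On the branches at the last three points, respectively,
\[
\frac{\ord\tau}{\ord s}=\frac Xp,\qquad \frac{\ord(1-\tau)}{\ord(1-s)}=\frac Yq,\qquad \frac{\ord\tau}{\ord s}=\frac Zr.
\]
Let $m=\deg_\tau\Phi$ and $n=\deg_s\Phi$ be the degrees of the functions $s$ and $\tau$ on this curve.
Counting the poles, the zeros of $\tau$ and the zeros of $1-s$, we find that
\begin{equation}\label{int}
n/m=Z/r,\qquad pn/X\in\Z,\qquad Ym/q\in\Z.
\end{equation}
Moreover $\Phi(s,0)$ is a constant multiple of $s^n$, and the coefficient of $\tau^m$ in $\Phi$ is constant.

From $f_3^k=\tau^ps^{-X}$ and $f_3^\Delta=(1-s)^Y(1-\tau)^{-q}$ we see that $\Phi$ divides
\[
\Psi=s^{k_1}(1-s)^{k_2}-\tau^{k_3}(1-\tau)^{k_4},\qquad (k_1,k_2,k_3,k_4)=(X\Delta,Yk,p\Delta,qk).
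\]
Put $k_5=k_1+k_2$ and $k_6=k_3+k_4$, so that $k_5/k_6=Z/r$. The vector field
\[
\vartheta=(k_3-k_6\tau)\,s(1-s)\,\partial_s+(k_1-k_5s)\,\tau(1-\tau)\,\partial_\tau
\]
satisfies $\vartheta\Psi=(k_1-k_5s)(k_3-k_6\tau)\Psi$.
As in Darboux's theory of invariant curves, it follows that $\vartheta\Phi=\Lambda\Phi$, where $\Lambda$ has degree at most 1 in each variable.
Setting $\tau=0$, and comparing the coefficients of $\tau^{m+1}$, we get
\[
\Lambda=k_3n(1-s)-m(k_1-k_5s)\tau.
\]

At the point $(k_1/k_5,k_3/k_6)$ the field $\vartheta$ vanishes, and $\Lambda$ takes the nonzero value $\Lambda_0=nk_2k_3/k_5$.
The linear part of $\vartheta$ there has eigenvalues $\pm\mu$, where $\mu^2=k_1k_2k_3k_4/(k_5k_6)$.
The lowest homogeneous part of $\Psi$ at this point is either a constant, or a quadratic form annihilated by the linear part. Such a quadratic form is a product of the two linear eigenforms.
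The lowest part of $\Phi$ divides that of $\Psi$ and has eigenvalue $\Lambda_0$. Hence $\Lambda_0^2=\mu^2$, that is,
\[
n^2=\frac{qXZ}{pYr},\qquad\text{or equivalently}\qquad \frac{pn}X\cdot\frac{Ym}q=1.
\]
By \eqref{int}, $X=pn$ and $q=Ym$.

Put $U=a^p$, $V=b^Y$ and $g=\gcd(m,n)$. For a suitable power $W$ of $c$, the system \eqref{sys} becomes
\[
U+V^m=W^{m/g},\qquad U^n+V=W^{n/g}.
\]
In particular $U,V<W$. If $n>g$, then $V=W^{n/g}-(U^g)^{n/g}\ge W$, which is false. So $n=g$, and similarly $m=g$.
Since $n=X/p>Z/r=1$, the relation $U^n-U=V^n-V$ gives $U=V$. This contradicts the coprimality of $a$ and $b$.
\end{proof}

\section{Proof of Theorem \ref{th3}}\label{sec-th3}

Let $(f_1,f_2,f_3)$ be split. Write $f_j=\lambda_jg_j$, where $\lambda_j\in\Q$ and $g_j$ is a primitive integral form of degree $r_j$.
Let $R\ge2$ be an upper bound for all the numbers $r_j$, ${\rm h}(\lambda_j)$ and $\log\|g_j\|$.
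The constants below do not depend on $R$.

\begin{lem}\label{split}
Suppose that the forms represent $(a,b,c)$, that \eqref{sys} holds with $a^X>b^Y$, and that $H$ is large with $H\ge R^8$.
Then the results of Sections \ref{sec-pre} to \ref{sec-th2} apply, and
\[
\delta>\delta_0,\qquad \max\{X,Y,Z\}\ll R^6.
\]
\end{lem}

\begin{proof}
Put $h=\log\max\{|u_0|,|v_0|\}$.
Given two coprime integral forms of degree and logarithmic norm $O(R)$, their resultant shows that one of them, say $g$, satisfies
\begin{equation}\label{res}
\log|g(u_0,v_0)|\ge h\deg g-O(R^2).
\end{equation}
Applied to $g_1$ and $g_2$, this gives $H=pr_1h+O(R^2)$. In particular $h\gg H/R$.

Write $g_1=g_4g_5$ with non-constant integral factors, where $g_5$ satisfies \eqref{res}.
Then $\log a\ge h-O(R^2)$, and in the same way $\log b\ge h-O(R^2)$.
So $a$ and $b$ are large, and the earlier results apply. By Lemma \ref{basic}\,(ii), and since $pr_1=qr_2=rr_3$,
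\begin{gather*}
\log a=(1-\delta)r_1h+O(R^2),\qquad \log b=r_2h+O(R^2+L),\\
\log c=r_3h+O(R^2).
\end{gather*}
It follows that $1-\delta\ge1/(2R)$.

We apply Lemma \ref{two}, with $2R$ in place of $R$, to
\[
(U_0,V_0,W_0)=(a^X,b^Y,c^Z),\qquad (m_1,m_2,m_3)=(X,Y,Z).
\]
Let $n_1,n_2,n_3$ be the greatest common divisors of $a,b,c$ with the values of $g_1,g_2,g_3$ at $(u_0,v_0)$, respectively.
Their logarithms differ from $\log a,\log b,\log c$ by at most $R$.
Put $\theta=(Y\log b)/N\in(0,1)$, so that $\beta_4=(1-\theta)N$. By the choice of $g_5$,
\[
\alpha_4\ge r_1h-\log a-O(R^2)=\delta r_1h-O(R^2),
\]
which is positive by Lemma \ref{delta}.
We also have $X\log a=N+O(1)$ and $r_1/r_4\ge1+1/R$. The four terms of $\Sigma$ therefore give
\begin{align*}
\frac{\Sigma}{hN}&\ge(1-\delta)+\theta+1+\delta(1-\theta)\Bigl(1+\frac1R\Bigr)-O\Bigl(\frac{R^2+L}h\Bigr)\\
&=2+(1-\delta)\theta+\frac{\delta(1-\theta)}R-O\Bigl(\frac{R^2+L}h\Bigr).
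\end{align*}
Since $\delta\gg L^{-2}$ and $R\le H^{1/8}$, this is at least $2+\delta/(4R)$. Hence
\[
\min\{h,N/h\}\ll(R^2/\delta)^3\ll H^{3/4}L^6.
\]
As $h\gg H^{7/8}$, the minimum is $N/h$.
Each of $\log a,\log b,\log c$ is $\gg h$, so
\[
\max\{X,Y,Z\}\ll(R^2/\delta)^3\ll H^{3/4}L^6.
\]
If $\delta\le\delta_0$, this contradicts the bound $Z\gg H/L$ of Lemma \ref{delta}. Both assertions follow.
\end{proof}

Now fix the forms, and let $H$ be large in terms of them.
By Lemma \ref{split}, a second solution $(X,Y,Z)$ is bounded.
By Lemma \ref{basic}\,(i), $X/p>Z/r$ and $Z/r\ne Y/q$.
Since $Y\log b<Z\log c$ and $\log b=H/q+O(L)$, we must have $Z/r>Y/q$.
Lemma \ref{fixed}, applied to each of the finitely many possible exponents, completes the proof of Theorem \ref{th3}.

\section{Proof of Theorem \ref{th1}}\label{sec-th1}

Let $a^2+b^2=c^r$ with $r\ge2$. Then $c$ is odd. Factorization in $\Z[\sqrt{-1}]$ gives coprime integers $u_0,v_0$ and a unit $\varepsilon$ with
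\[
a+b\sqrt{-1}=\varepsilon\beta^r,\qquad \beta=u_0+v_0\sqrt{-1},\qquad c=u_0^2+v_0^2.
\]
So $(a,b,c)$ is represented by the real and imaginary parts of $\varepsilon(u+v\sqrt{-1})^r$ together with $u^2+v^2$.
These forms are squarefree and pairwise coprime.
The imaginary part of $(u+v\sqrt{-1})^r$ is divisible by $v$. Its real part is divisible by $u$ if $r$ is odd, and is a difference of two squares if $r$ is even.
Thus the triple is split, and we may take $R=r$.

By Theorem \ref{th3}, the assertion holds for each fixed $r$. So we may assume that $r$ is large, and hence that $H$ is large.
Proposition \ref{baker}, applied to
\[
4ab/c^r=\bigl|(\beta/\bar\beta)^{2r}-1\bigr|,
\]
gives $\log\min\{a,b\}\ge H/2-O(\log c\,\log r)$.

Suppose that there is a second solution, labelled as in Section \ref{sec-pre}.
Then $\delta\ll(\log r)/r$, and in particular $\delta\le\delta_0$.
Lemma \ref{delta} gives $r\ll L^2\log r\ll L^3$, so $H\ge r^8$.
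Lemma \ref{split} now yields $\delta>\delta_0$, a contradiction. This proves Theorem \ref{th1}.

\section{Concluding remarks}

Neither Conjecture \ref{terai} nor the conjecture of Scott and Styer is proved here in full.
We have not computed $\mathcal C_1$, and the value given by the proof is surely too large for the remaining cases to be checked directly.

The reducibility of $f_1$ is essential in Lemma \ref{split}.
Without it, $\Sigma/(hN)$ exceeds 2 only by about $(1-\delta)\theta$, and $\theta$ is very small when $Y=1$ and $X$ is large.
The same difficulty occurs for $a+b=c$ and $a^X+b=c^Z$, that is, for the equation $a^X-a=c^Z-c$ in coprime integers.
Theorem \ref{th2} settles this system for large $c$ only when $\log a$ is close to $\log c$.

\begin{prob}
Prove that there are only finitely many exceptions to uniqueness in each of the following cases.
\begin{itemize}
\item[\rm(i)] $(a,b,c)$ is represented by a fixed triple of forms with $p,q,r\ge2$ which is not split.
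\item[\rm(ii)] $a+b=c$, apart from the triples with $\{a,b\}=\{2,2^n-1\}$.
\end{itemize}
\end{prob}

\end{document}
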